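\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}
\newcommand{\mot}{\mathfrak m}
\newcommand{\sH}{\mathsf H}
\newcommand{\MR}{\mathsf{MR}}
\newcommand{\w}{\mathrm w}
\newcommand{\sh}{\mathbin{\sqcup\!\sqcup}}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
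\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\gr}{gr}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\title{The motivic relations between polyzetas at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Résumé.} {\small Nous déterminons toutes les relations motiviques entre polyzêtas aux racines de l'unité, tous niveaux confondus. Outre le produit de mélange et les formules d'inversion en profondeur un, il suffit d'une famille de relations linéaires, provenant des courbes monomiales.}

\medskip
\noindent{\bf Abstract.} {\small We determine all motivic relations between polyzetas at roots of unity, for all levels at once. They are generated by the shuffle product, the inversion formulas in depth one, and one explicit linear family: the value of a multiple polylogarithm at a torsion point does not depend on the monomial curve along which that point is reached. This family contains the second shuffle and distribution relations, which are known not to suffice. The scheme defined by our relations is therefore the motivic torsor. The proof rests on a vanishing theorem for the homology of $\GL_m(\Q)$, which we deduce from Franke's description of automorphic forms.}

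\section{Abridged version}

Let $\mu$ be the group of all complex roots of unity. The \emph{polyzetas at roots of unity}, or cyclotomic multiple zeta values, are the convergent sums
\[
\Li_{s_1,\dots,s_m}(\sigma_1,\dots,\sigma_m)=\sum_{n_1>\dots>n_m>0}\frac{\sigma_1^{n_1}\cdots\sigma_m^{n_m}}{n_1^{s_1}\cdots n_m^{s_m}},\qquad \sigma_i\in\mu .
\]
Such a sum has \emph{level} $N$ if all $\sigma_i$ lie in $\mu_N$. The basic problem is to describe the algebraic relations over $\Q$ between these numbers. Racinet \cite{R1,R2} gathered the double shuffle, regularisation and distribution relations into a scheme DMRD and proved that it is a torsor over the affine line. These relations were expected to be complete at level~1. For other levels he proposed no complete system, and DMRD is in fact incomplete, for instance at level~4 in weight~3 \cite{Zhao}.

Since the transcendence questions are out of reach, one asks for the relations between the motivic versions of these numbers. By Grothendieck's period conjecture there should be no others. A complete system was found at level~2 by Hirose and Sato \cite{HS}. One is now known at level~1, by Brown's theorem \cite{Br} and the recent proofs of the Deligne--Drinfeld conjecture \cite{OA,Wi,Hi}. At these two levels, and at the few others treated by Deligne \cite{D2}, the dimensions are dictated by $K$-theory. At a general level they are not, because cusp forms intervene \cite{G1}, and we know of no complete system in the literature. Kupers, Rudenko and Sierra \cite{KRS} have presented the motivic Lie coalgebra of any number field. Their relations hold modulo products and $2\pi i$, and involve arbitrary elements of the field.

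We give a complete system that involves only roots of unity. Replace each $\sigma_i$ by $\sigma_it^{a_i}$, where the $a_i$ are integers with positive partial sums. The resulting function of $t$ is a rational combination of iterated integrals on $\mathbb G_m\smallsetminus\mu$, given by a simple recursion. Setting $t=1$ expresses the original polyzeta through polyzetas of higher level. We call this a \emph{monomial relation}. Our main result, Theorem~\ref{main}, is that the monomial relations, the shuffle product and the inversion formulas for classical polylogarithms generate all motivic relations.

The relations are described in sections \ref{s:inv}--\ref{s:formal}, and the theorem is stated in section~\ref{s:main}. Sections \ref{s:St} and \ref{s:lin} show that, modulo products and lower depth, the monomial relations make depth $m$ polyzetas invariant under $\GL_m(\Q)$. Section~\ref{s:reg} isolates a submodule of \emph{regular} elements, free of logarithmic divergences. Sections \ref{s:aut} and \ref{s:van} show that it has no homology in degrees below $m$ when $m\ge2$. The cusp forms that obstruct at a fixed level disappear here, because their Satake parameters cannot occur in a Schwartz space. Section~\ref{s:inj} compares the outcome with the motivic coproduct.

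Several ideas come from earlier work. The link between cyclotomy and the homology of general linear groups is Goncharov's \cite{G1}. The description of polylogarithms on a torus by two Steinberg modules is due to Charlton, Radchenko and Rudenko \cite{CRR}, building on \cite{MPW}, and section~\ref{s:St} is in substance theirs. Relations obtained by moving a parameter recall the confluence relations of \cite{HS}, and invariance under $\GL_m(\Q)$ recalls the subdivision relations of \cite{GPZ}. The use of infinitely many primes to discard automorphic representations follows \cite{BFG,BY}.

\section{Conventions, notations}

Let $X=\{x_0\}\cup\{x_\sigma\}_{\sigma\in\mu}$, and let $\fh$ be the $\Q$-span of the words in $X$, with the shuffle product $\sh$. Juxtaposition is concatenation. The \emph{weight} of a word is its length, and its \emph{depth} is the number of letters other than $x_0$. Attach to $x_0$ the form $dt/t$ and to $x_\sigma$ the form $\sigma\,dt/(1-\sigma t)$. Write $I(w;t)$ for the iterated integral from $0$ to $t$, the first letter being outermost. A word is \emph{admissible} if it is nonempty and does not end in $x_0$. It is \emph{convergent} if moreover it does not begin with $x_1$.

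We use the following facts from \cite[\S5 and Th.~6.8]{DG}; see also \cite[\S2]{Gl}.

\begin{itemize}
\item[(M1)] Regularised motivic iterated integrals from $0$ to $1$ define a graded algebra morphism $I^\mot:\fh\to\cH$ that kills $x_0$ and $x_1$. Here $\cH$ is the algebra of motivic polyzetas at roots of unity, an integral domain. Setting the motivic $2\pi i$ to zero gives a connected graded commutative Hopf algebra $\cA$, and $\cH\cong\cA\otimes\Q[2\pi i]$ as comodule algebras. The group $\Spec\cA$ acts by the law $\circledast$ of \cite{R1}. An element $\psi$ of its Lie algebra acts on series in $X$ by $s_\psi\Phi=\psi\Phi+d_\psi\Phi$. The derivation $d_\psi$ sends $x_0$ to $0$ and $x_\sigma$ to $[x_\sigma,t_\sigma\psi]$, where $t_\sigma$ multiplies the indices by $\sigma$.

\item[(M2)] The classes $[n,\sigma]\in\cA$ of the words $x_0^{n-1}x_\sigma$, for $(n,\sigma)\ne(1,1)$, are primitive. Let $D$ be their span. The linear relations between them are generated by
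\[
[n,\sigma]=r^{n-1}\sum_{\eta^r=\sigma}[n,\eta]\quad(r\ge1),\qquad [n,\sigma^{-1}]=(-1)^{n-1}[n,\sigma].
\]
\end{itemize}

Groups of rational points are discrete. We often use Shapiro's lemma and the \emph{centre principle}: if $z$ is central in a group and $z-1$ is invertible on a module, then that module has no homology.

\section{Inversion relations}\label{s:inv}

Put $\tau=4(x_{\sqrt{-1}}-x_{-\sqrt{-1}})$, so that $I(\tau;1)=2\pi i$. For $\sigma=e^{2\pi i\theta}$ with $0\le\theta<1$, and $(n,\sigma)\neq(1,1)$, consider
\begin{equation}\label{inv}
x_0^{n-1}x_\sigma+(-1)^nx_0^{n-1}x_{\sigma^{-1}}+\frac{B_n(\theta)}{n!}\,\tau^{\sh n},
\end{equation}
where $B_n$ is the Bernoulli polynomial. This element is killed by $I^\mot$. Indeed, by (M2) its image has trivial coaction, so it is a rational multiple of $(2\pi i)^n$. Its period vanishes by the Fourier expansion of $B_n$. For $n=1$ these are the relations of weight one of \cite{R1}.

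\section{Monomial relations}\label{s:mon}

Let $w=x_0^{s_1-1}x_{\sigma_1}\cdots x_0^{s_m-1}x_{\sigma_m}$ be admissible and let $b\in\Z_{>0}^m$. For $|t|<1$ put
\[
I_b(w;t)=\sum_{k_1,\dots,k_m\ge1}\frac{(\sigma_1t^{b_1})^{k_1}\cdots(\sigma_mt^{b_m})^{k_m}}{n_1^{s_1}\cdots n_m^{s_m}},\qquad n_j=k_j+\dots+k_m .
\]
This is the iterated integral of $w$ from $0$ to $1$ with each $\sigma_i$ replaced by $\sigma_it^{b_i}$. For $b=(1,\dots,1)$ it equals $I(w;t)$. We collect words in the generating series
\begin{equation}\label{gen}
\w(\sigma;u)=(1-u_1x_0)^{-1}x_{\sigma_1}\cdots(1-u_mx_0)^{-1}x_{\sigma_m}.
\end{equation}
Put $b_0=0$, $\sigma_0=1$, $a_j=b_j-b_{j-1}$ and $\rho_j=\sigma_j/\sigma_{j-1}$. When $a_j\neq0$, put
\[
\xi_j=\sum_{\eta^{a_j}=\rho_j}x_\eta+\max(0,-a_j)\,x_0 .
\]

\begin{prop}
There is a unique combination $W_b(w)$ of admissible words such that $I_b(w;t)=I(W_b(w);t)$. It has rational coefficients, the same weight as $w$, and depth at most $m$. The series $W=W_b(\w(\sigma;u))$ is given by
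\begin{equation}\label{rec}
W=\Bigl(1-\bigl(\textstyle\sum_ja_ju_j\bigr)x_0\Bigr)^{-1}\displaystyle\sum_{j:\,a_j\ne0}\Bigl(\xi_j\,(W_j'-W_j'')-a_jx_0W_j''\Bigr).
\end{equation}
Here $W'_j$ is the series obtained by deleting $\sigma_j,b_j,u_j$, and $W''_j$ is the one obtained by deleting $\sigma_{j-1},b_{j-1},u_j$. By convention $W''_1=0$, and the series is $1$ when $m=0$.
\end{prop}

\begin{proof}
Uniqueness is the linear independence of iterated integrals. The generating function of the $I_b$ is $F=\sum_k\prod_j(\sigma_jt^{b_j})^{k_j}(n_j-u_j)^{-1}$. Since $\sum b_jk_j=\sum a_jn_j$, we have
\[
\Bigl(t\frac d{dt}-\sum_ja_ju_j\Bigr)F=\sum_ja_jF_j,
\]
where $F_j$ is the same sum without the factor $(n_j-u_j)^{-1}$. Let $y=\rho_jt^{a_j}$. In $F_j$, sum the geometric series in $k_j$, with $k_{j-1}+k_j$ fixed if $j\geq2$. This gives $F_j=\frac y{1-y}(F'_j-F''_j)-F''_j$, with deletions as in the statement. Finally, $a_j\frac y{1-y}\frac{dt}t=-d\log(1-y)$ is the form attached to $\xi_j$. Integrating from $0$ gives \eqref{rec}.
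\end{proof}

The \emph{monomial relations} are the elements $W_b(w)-w$ with $w$ convergent. For example, let $y_r(\sigma)=\sum_{\eta^r=\sigma}x_\eta$. For $b=(r,r+a)$ with $a>0$ one finds
\[
W_b(x_\sigma x_\rho)=y_r(\sigma)\,y_{r+a}(\rho)+y_a(\rho/\sigma)\bigl(y_r(\sigma)-y_{r+a}(\rho)\bigr)-a\,x_0\,y_{r+a}(\rho).
\]
Constant vectors $b$ give the distribution relations for convergent words. Decomposing the domain of summation writes $I(w;t)I(w';t)$ as a sum of series $I_b$ with all $b_i\in\{1,2\}$. So these $b$ give the second shuffle relations.

\begin{prop}\label{valid}
If $w$ is convergent, then $I^\mot(W_b(w))=I^\mot(w)$.
\end{prop}

\begin{proof}
We use the specialisation argument by which Goncharov \cite{G3} lifts the second shuffle relation. Take $N$ so large that $\sigma_i\in\mu_N$ and that, over $Y=\mathbb G_m\smallsetminus\mu_N$, any two of the points $0,1,\infty,\sigma_i^{-1}t^{-b_i}$ are identically equal or everywhere distinct. Identities between motivic periods can be tested in the category of systems of de Rham and Betti realisations over $\Q(\mu_N)$ \cite[2.14]{DG}.

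Consider the unipotent torsor of paths from $0$ to $1$ on $\mathbb G_m\smallsetminus\{\sigma_i^{-1}t^{-b_i}\}$. The functions on it form an admissible unipotent variation on $Y$. Its de Rham bundle has as basis the words in $x_0$ and the letters attached to the moving points. Its connection \cite[Th.~2.2]{G2} deletes one letter at a time, and preserves the span of the admissible words and the empty word. For $0<t<1$ the straight path is a flat Betti covector, whose value on $w$ is $I_b(w;t)$.

For $c=0,1$, let $\lambda_c(w)$ be the motivic period defined by $w$ and this covector in the fibre at the standard tangential base point at $t=c$. Parallel transport is a morphism of realisations \cite{HZ,D1}. Hence
\[
\lambda_1(w)=\sum_yI^\mot(y)\,\lambda_0(\nabla_yw),
\]
where $y$ runs through the words in $X$ and $\nabla_y$ is the corresponding composite of coefficients of the connection.

The $\lambda_c$ are computed by composing paths on the stable limit curve. At $t=0$ the moving points have gone to $\infty$, and their forms restrict to zero on the component that contains the path. So $\lambda_0$ kills admissible words. The right-hand side is therefore $I^\mot(W)$, where the coefficient of $y$ in $W$ is that of the empty word in $\nabla_yw$. The same computation with complex periods and variable $t$ shows that $W=W_b(w)$.

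At $t=1$ the path crosses the main component, on which the letters become $x_0$ and the $x_{\sigma_i}$. It may then continue on components lying above the point $1$. The first letter of $w$ is regular at $1$, so it restricts to zero on them. Only the main component contributes, and $\lambda_1(w)=I^\mot(w)$.
\end{proof}

\section{Formal objects}\label{s:formal}

\begin{defi}
Let $J$ be the ideal of $(\fh,\sh)$ generated by $x_0$, $x_1$, the inversion relations \eqref{inv} and the monomial relations. Put $\cZ=\fh/J$ and $\MR=\Spec\cZ$.
\end{defi}

Thus, for a commutative $\Q$-algebra $k$, the set $\MR(k)$ consists of the group-like series $\Phi$ in $X$ over $k$ that are orthogonal to these generators. The coefficient $(\Phi|\tau)$ defines a morphism $\MR\to\A^1$, whose fibres we denote by $\MR_\lambda$.

Let $\fq$ be the space of indecomposables of $\cZ/\tau\cZ$, filtered by depth. Shuffling with $x_0$ removes terminal letters $x_0$. So $\gr_0\fq=0$, and $\gr_m\fq$ is spanned by the admissible words of depth $m$.

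\begin{lem}\label{div}
In $\fq$ we have $W_b(w)=w$ for every admissible word $w$ that is not a power of $x_1$.
\end{lem}

\begin{proof}
Write $w=x_1^jw'$ with $w'$ convergent, and argue by induction on $j$. The case $j=0$ is a defining relation. Let $j>0$. The functions $I_b$ are iterated integrals, so they satisfy the shuffle formula, each letter carrying its exponent $b_i$. Hence the sum of the $W_{b''}(w'')$ over all shuffles $w''$ of $x_1^j$ and $w'$ is a product, and it vanishes in $\fq$. So does the sum of the $w''$. One of these shuffles is $w$, and all the others begin with fewer than $j$ letters $x_1$.
\end{proof}

\section{Statement of the main result}\label{s:main}

\begin{theo}\label{main}
The kernel of $I^\mot$ is $J$. In other words, every motivic relation between polyzetas at roots of unity, of any level, weight and depth, follows from the shuffle product, the inversion relations and the monomial relations.
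\end{theo}

\begin{cor}\label{tors}
The fibre $\MR_0$, with the law $\circledast$, is the image of the unipotent motivic Galois group acting on the fundamental groupoids of the curves $\mathbb G_m\smallsetminus\mu_N$. For every commutative $\Q$-algebra $k$ and every $\lambda\in k$, the set $\MR_\lambda(k)$ is nonempty, and $\MR_0(k)$ acts on it freely and transitively.
\end{cor}

For comparison, the main theorem of \cite{R1} gives such a torsor structure to DMRD at each finite level, under a group that is in general larger than the motivic one.

Sections \ref{s:inv} and \ref{s:mon} show that $J\subset\ker I^\mot$. The rest of the paper proves the reverse inclusion. From now on $V$ is a $\Q$-vector space of dimension $m$.

\section{Steinberg modules and symbols}\label{s:St}

The Steinberg module $\St(V)$ is the top reduced rational homology of the Tits building of $V$, with $\St(0)=\Q$. It is spanned by apartments $[v_1,\dots,v_m]$. These are antisymmetric, depend only on the lines $\Q v_i$, and satisfy
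\[
[\dots,a,b,\dots]=[\dots,a,c,\dots]+[\dots,c,b,\dots]\qquad(0\neq c\in\Q a+\Q b).
\]
Concatenation defines products $\St(V')\otimes\St(V'')\to\St(V)$ for $V=V'\oplus V''$.

For $W\subset V$ there is a residue $\res_W:\St(V)\to\St(W)\otimes\St(V/W)$. It sends $[v_1,\dots,v_m]$ to $[v_1,\dots,v_d]\otimes[v_{d+1},\dots,v_m]$ if $v_1,\dots,v_d$ span $W$, and to $0$ if no subfamily spans $W$. Residues are coassociative. The residue of a product is zero unless $W=(W\cap V')\oplus(W\cap V'')$, in which case it is the product of the residues up to sign. We need two standard forms of the Solomon--Tits theorem (see \cite{MPW,CRR}).

\begin{itemize}
\item[(St1)] For fixed $U\subset V$, the products give an isomorphism $\bigoplus_{W\oplus U=V}\St(W)\otimes\St(U)\to\St(V)$. Its inverse is given by the $\res_W$.
\item[(St2)] For $V\ne0$, the residues along lines give an exact sequence
\[
0\to\St(V)\to\bigoplus_{\dim U=1}\St(V/U)\to\bigoplus_{\dim U=2}\St(V/U)\to\dots\to\St(0)\to0 .
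\]
\end{itemize}

Put $\St^2(V)=\St(V)\otimes\St(V)$, with the componentwise product. The word \emph{product} will always refer to a decomposition with $V',V''\ne0$. For $V=L\oplus H$ with $L$ a line, define
\[
\rho_{L,H}:\St^2(V)\to\St^2(H),\qquad a\otimes c\mapsto \res_L(a)\otimes c_H .
\]
Here $V/L$ is identified with $H$, and $c=\sum_H[L]\,c_H$ is the decomposition (St1). Iterating gives the \emph{symbol}
\[
s(x)=\sum_{L,H}\bigl(L\,\big|\,s(\rho_{L,H}x)\bigr),
\]
a finite combination of ordered decompositions $(L_1|\cdots|L_m)$ of $V$ into lines. The maps $\rho$ obey the Leibniz rule, so the symbol of a product is the shuffle of the symbols.

For a basis $v=(v_1,\dots,v_m)$, put $v_0=0$, $e_j=v_j-v_{j-1}$ and
\[
\langle v\rangle=[e_1,\dots,e_m]\otimes[v_1,\dots,v_m]\in\St^2(V).
\]
Let $v^j$ be $v$ with $v_j$ omitted. Apply the three-term relation to $v_{j-1},v_j,e_j$. It shows that the only nonzero components of $\langle v\rangle$ are
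\begin{equation}\label{rho}
\rho_{\Q e_j,\,\mathrm{span}\,v^j}\langle v\rangle=\langle v^j\rangle\quad(j\ge1),\qquad
\rho_{\Q e_j,\,\mathrm{span}\,v^{j-1}}\langle v\rangle=-\langle v^{j-1}\rangle\quad(j\ge2).
\end{equation}

Let $h$ be a linear form on $V$. Call a family of vectors \emph{normalised} if $h$ takes the value $1$ on each of them.

\begin{lem}\label{basis}
Let $h\ne0$ and $x\in\St^2(V)$. For a normalised basis $v$, let $x_v$ be the coefficient of $(\Q v_1|\cdots|\Q v_m)$ in $s(x)$. Then $x-\sum_vx_v\langle v\rangle$ is a sum of products. It is zero if no line occurring in $s(x)$ lies in $\ker h$.
\end{lem}

\begin{proof}
Apply (St1) to the first factor with $U=\ker h$, and to the second with $U=L$. It follows that the $\rho_{L,H}$ with $h(L)\ne0$ give an isomorphism from $\St^2(V)$ to $\bigoplus_{L,H}\St^2(H)$. In particular $s$ is injective, by induction.

Let $v_1,\dots,v_j$ be normalised, $V=\Q v_1\oplus\dots\oplus\Q v_j\oplus K$ with $K\subset\ker h$, and $y\in\St^2(K)$. By \eqref{rho}, the isomorphism sends $\langle v_1,\dots,v_j\rangle y$ to $\langle v_2,\dots,v_j\rangle y$, in the single summand $L=\Q v_1$. By induction, $\St^2(V)$ is the direct sum of the spaces $\langle v_1,\dots,v_j\rangle\St^2(K)$. Moreover, the component $y$ of $x$ is recovered from the terms of $s(x)$ that begin with $\Q v_1,\dots,\Q v_j$ and continue with lines of $K$. Both assertions follow.
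\end{proof}

\section{Linearisation of the relations}\label{s:lin}

For a lattice $\Lambda\subset V$, let $\mu_\Lambda$ be the Haar probability measure on its closure $\hat\Lambda\subset V\otimes\A_f$. Let $S(V)$ be the $\Q$-span of the measures $\chi\mu_\Lambda$, where $\chi:\Lambda\to\mu$ is a character. For $\Lambda\subset\Lambda'$ we have
\begin{equation}\label{refine}
\chi\mu_\Lambda=\sum_{\chi'|_\Lambda=\chi}\chi'\mu_{\Lambda'} .
\end{equation}
Thus $S(V)\otimes\C$ is the space of all locally constant densities with compact support. Put
\[
M(V)=S(V)\otimes\Sym V .
\]
We have $M(V'\oplus V'')=M(V')\otimes M(V'')$, and push-forward gives surjections $M(V)\to M(V/U)$. The map $M(V)\to M(0)=\Q$ is called the \emph{mass}, and its kernel is denoted $M^0(V)$.

Let $v$ be a basis, spanning the lattice $\Lambda_v$. For $\varphi\in M(V)$ supported in $\hat\Lambda_v$, define $\w(v,\varphi)\in\fh$ by linearity from
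\[
\w\bigl(v,\ \chi\mu_{\Lambda_v}\otimes\exp u\bigr)=\w\bigl(\chi(v_1),\dots,\chi(v_m);u_1,\dots,u_m\bigr),\qquad u=\textstyle\sum u_je_j .
\]
This identifies such $\varphi$ with the combinations of admissible words of depth $m$. The mass is the coefficient of $x_1^m$. The usual shuffle formula for the series \eqref{gen} reads
\begin{equation}\label{shuf}
\w(v',\varphi')\sh\w(v'',\varphi'')=\sum_{v\text{ shuffle of }v',v''}\w(v,\varphi'\otimes\varphi'').
\end{equation}

For a linear form $h$, and with $x_v$ as in Lemma~\ref{basis}, put
\[
\Psi_h(x\otimes\varphi)=\sum_{v\text{ normalised}}x_v\,\w(v,\varphi)\qquad(x\in\St^2(V),\ \varphi\in M(V)).
\]
The support conditions hold once $h$ is replaced by a sufficiently divisible multiple, which we always do. By \eqref{shuf}, $\Psi_h$ sends products to shuffle products.

\begin{prop}\label{top}
Suppose that the $b_i=h(v_i)$ are positive integers and that $\varphi$ is supported in $\hat\Lambda_v$. Then $\Psi_h(\langle v\rangle\otimes\varphi)$ is the depth $m$ part of $W_b(\w(v,\varphi))$.
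\end{prop}

\begin{proof}
Take $\varphi=\chi\mu_{\Lambda_v}\otimes\exp u$. In the notation of section~\ref{s:mon}, $a_j=h(e_j)$, $\rho_j=\chi(e_j)$ and $\sum a_ju_j=h(u)$. In top depth, \eqref{rec} becomes
\[
W=(1-h(u)x_0)^{-1}\sum_{h(e_j)\ne0}\ \sum_{\eta^{a_j}=\rho_j}x_\eta\,(W'_j-W''_j).
\]
We check that $\Psi_h$ obeys the same recursion. For a normalised basis, the first factor of \eqref{gen} is $(1-h(u)x_0)^{-1}$. The later factors involve only the component of $u$ in the span of the last $m-1$ vectors. Now use \eqref{rho}. We have $\Lambda_v=\Z e_j\oplus\Lambda_{v^j}=\Z e_j\oplus\Lambda_{v^{j-1}}$, and in either hyperplane the component of $u$ has the coordinates $u_i$, $i\ne j$. The normalised generator of $\Q e_j$ is $e_j/a_j$. By \eqref{refine}, the measure $\chi\mu_{\Z e_j}$ then contributes $\sum_{\eta^{a_j}=\rho_j}x_\eta$.
\end{proof}

\begin{prop}\label{indep}
Let $m\ge2$ and $y\in\St^2(V)\otimes M^0(V)$. The class of $\Psi_h(y)$ in $\gr_m\fq$ does not depend on $h\ne0$. It defines a surjection
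\[
\Psi:H_0\bigl(\GL(V);\St^2(V)\otimes M^0(V)\bigr)\to\gr_m\fq
\]
that kills $x\otimes\varphi$ whenever $x$ is a product.
\end{prop}

\begin{proof}
Let $\varphi\in M^0(V)$. Lemma~\ref{div} and Proposition~\ref{top}, with $b$ constant, show that the class $[v,\varphi]$ of $\w(v/n,\varphi)$ is the same for all sufficiently divisible $n>0$. So the class of $\Psi_h(x\otimes\varphi)$ depends only on the ray of $h$. It is zero if $x$ is a product. By the same two results, the class of $\Psi_h(\langle v\rangle\otimes\varphi)$ is $[v,\varphi]$ whenever all $h(v_i)$ are positive.

Fix $x$. The lines occurring in $s(x)$ define a finite hyperplane arrangement in $V^*$. Suppose that $h\ne0$ lies in the closure of the face containing $h'$. By Lemma~\ref{basis}, $x$ is congruent modulo products to a combination of elements $\langle v\rangle$, where $h(v_i)=1$ and the lines $\Q v_i$ occur in $s(x)$. Then all $h'(v_i)$ are positive. So $h$ and $h'$ give the same class. Since $m\ge2$, any two nonzero faces are joined by a chain of such incidences.

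Independence of $h$ implies invariance under $\GL(V)$. The image contains every admissible word of depth $m$ other than $x_1^m$, and $x_1^m$ is a product.
\end{proof}

We now write the motivic coproduct in the same terms. For a line $L$, (M2) and \eqref{refine} give a canonical isomorphism
\begin{equation}\label{D}
H_0(\GL(L);M^0(L))=D .
\end{equation}
For a generator $e$ of $L$, extend the projection $M^0(L)\to D$ to a map $\ev_e:M(L)\to D$ by sending $\mu_{\Z e}$ to $0$. Changing $e$ changes $\ev_e$ by a map that factors through the mass.

The coproduct of $\cA$ respects the depth filtration. Let $\partial:\gr_m\cA\to D\otimes\gr_{m-1}\cA$ be its component of type $(1,m-1)$. Then
\begin{equation}\label{coact}
\partial\,\w(v,\varphi)=\sum_{j=1}^m\bigl(\ev_{e_j}\otimes\,\w(v^j,\cdot)\bigr)(\varphi)-\sum_{j=2}^m\bigl(\ev_{e_j}\otimes\,\w(v^{j-1},\cdot)\bigr)(\varphi).
\end{equation}
In each term, $\varphi$ is decomposed along $\Q e_j$ and the span of $v^j$, respectively $v^{j-1}$.

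This is the transpose of $s_\psi$ in depth one. To see it, let $c(\rho;u)=\sum_n(\psi|x_0^{n-1}x_\rho)u^{n-1}$ and $u_{m+1}=0$. The terms $\psi\Phi$ and $x_\sigma t_\sigma(\psi)$ give the first sum, with factors $c(\rho_j;u_j-u_{j+1})$. The terms $-t_\sigma(\psi)x_\sigma$ give the second, with factors $c(\rho_j^{-1};u_{j-1}-u_j)$, which equal $c(\rho_j;u_j-u_{j-1})$ by (M2). The components of $u$ along $e_j$ in the two decompositions are indeed $u_j-u_{j+1}$ and $u_j-u_{j-1}$.

\section{Regular elements}\label{s:reg}

Put $C(V)=\St(V)\otimes M(V)$, so that $\St^2(V)\otimes M(V)=\St(V)\otimes C(V)$. The spaces $C(V)$ have products, and (St1) gives $C(V)=\bigoplus_{U'\oplus U=V}C(U)\,C(U')$. Combining residues with push-forward gives maps
\[
\res_W:C(V)\to\St(W)\otimes C(V/W).
\]
One may think of $\res_W$ as the logarithmic divergence, along $W$, of a sum over a cone.

Let $F_dC(V)$ be the common kernel of the $\res_W$ with $\dim W>d$. The elements of
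\[
R(V)=F_0C(V)
\]
are called \emph{regular}. By (St2) it suffices to test the residues along lines. Products of regular elements are regular. For a line $L$ we have $R(L)=M^0(L)$, and in general $F_{m-1}C(V)=\St(V)\otimes M^0(V)$.

\begin{lem}\label{filt}
The residues give an isomorphism $\gr_d^FC(V)\cong\bigoplus_{\dim W=d}\St(W)\otimes R(V/W)$.
\end{lem}

\begin{proof}
The map is well defined by coassociativity, and injective by definition. Let $V=W\oplus W'$, $c\in\St(W)$ and $r\in R(W')$. Choose $\varphi\in M(W)$ of mass $1$. Since $r$ is regular, the product $(c\otimes\varphi)\,r$ has residues only along subspaces of $W$. Its residue along $W$ is $c\otimes r$.
\end{proof}

\begin{cor}\label{enough}
For $m\ge2$, the restriction of $\Psi$ to $\St(V)\otimes R(V)$ is surjective.
\end{cor}

\begin{proof}
Let $0<d<m$. By (St1) and the preceding proof, $\St(V)\otimes\gr_d^FC(V)$ is spanned by the classes of the elements $a'a''\otimes(c\otimes\varphi)r$, with $a'\in\St(W)$ and $a''\in\St(W')$. These are killed by $\Psi$. Descend from $d=m-1$.
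\end{proof}

For $U\subset V$ let $K_U=\ker(M(V)\to M(V/U))$. Thus $K_V=M^0(V)$.

\begin{cor}\label{resol}
For $m\geq1$ there is an exact sequence of $\GL(V)$-modules
\[
0\to R(V)\to T^1\to\dots\to T^m\to0,\qquad T^d=\bigoplus_{\dim U=d}\St(V/U)\otimes K_U .
\]
\end{cor}

\begin{proof}
Filter the complex $\bigoplus_{U}C(V/U)$, graded by $\dim U\ge0$, by means of Lemma~\ref{filt}. The graded piece attached to $W$ is the complex $\bigoplus_{U\subset W}\St(W/U)\otimes R(V/W)$. It is exact for $W\ne0$ by (St2). So our complex is a resolution of $R(V)$, and its part with $U\ne0$ is a resolution of $C(V)/R(V)$. By (St2), $\bigoplus_{U\ne0}\St(V/U)\otimes M(V)$ is a resolution of $C(V)$. It maps onto the former resolution with kernel $T^\bullet$.
\end{proof}

Let $P_U$ be the stabiliser of $U$, and $N_U\subset P_U$ the subgroup acting trivially on $V/U$. Identifying every complement $U'$ of $U$ with $V/U$ gives a $P_U$-equivariant map
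\[
\Sigma_U:C(V)=\bigoplus_{U'}C(U)\,C(U')\longrightarrow C(U)\otimes C(V/U).
\]

\begin{prop}\label{parab}
The map $\Sigma_U$ sends $R(V)$ into $R(U)\otimes R(V/U)$, and induces an isomorphism
\[
H_*(N_U;R(V))\cong H_*(\GL(U);R(U))\otimes R(V/U).
\]
\end{prop}

\begin{proof}
With $C$ in place of $R$, the isomorphism is Shapiro's lemma, because $N_U$ is transitive on the complements $U'$.

Let $W_1\subset U$ and $\bar W\subset V/U$. Evaluating on products shows that $(\res_{W_1}\otimes\res_{\bar W})\Sigma_U$ is, up to sign, a sum over the $W$ with $W\cap U=W_1$ and image $\bar W$. Its $W$-term is $\res_W$ followed by the analogues of $\Sigma_U$ for $\St(W)$ and $C(V/W)$. So $\Sigma_U$ respects the filtrations $F$, which proves the first assertion. By the five lemma, it remains to show that $\Sigma_U$ induces an isomorphism on the homology of $\gr_d^F$ for every $d>0$. We use induction on $\dim V$.

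Fix $\bar W$ and $\dim W_1$, and put $\bar U=U/W_1\subset V/W$. By Lemma~\ref{filt} and (St1), the corresponding part of the source is induced from the stabiliser of a pair $(W_1,W_2)$ with $W=W_1\oplus W_2$. This stabiliser and its module are
\[
\bigl(\GL(W_1)\times N_{\bar U}\bigr)\ltimes\Hom(V/W,W_1),\qquad \St(W_1)\otimes\St(\bar W)\otimes R(V/W).
\]
The corresponding part of the target is induced from
\[
\bigl(\GL(W_1)\times\GL(\bar U)\bigr)\ltimes\Hom(\bar U,W_1),\qquad\St(W_1)\otimes\St(\bar W)\otimes R(\bar U)\otimes R(V/(U+W)).
\]
The groups $\Hom(\cdot,W_1)$ and the scalars of $\GL(W_1)$ act trivially on these modules. A scalar $\lambda$ acts on $H_a(\Hom(\cdot,W_1);\Q)$ by $\lambda^a$. By the centre principle we may therefore drop the groups $\Hom(\cdot,W_1)$. The induction hypothesis for $\bar U\subset V/W$ then applies.
\end{proof}

\section{Homology with adelic coefficients}\label{s:aut}

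In this section scalars are extended to $\C$. Then $S(V)$ is the restricted tensor product of the local spaces of densities $S_p(V)$, and it is a smooth representation of $\GL(V)(\A_f)$. Let $S^0(V)$ be the subspace of mass zero.

Let $0\ne U\ne V$, $n=\dim V/U$ and $\fu=\Hom(V/U,U)$. We regard $\fu$ both as the unipotent radical of $P_U$ and as its Lie algebra. For $\cM$ smooth and $E$ algebraic,
\begin{equation}\label{nom}
H_a(\fu;\cM\otimes E)=\cM_\fu\otimes H_a^{\rm Lie}(\fu;E),
\end{equation}
where $\cM_\fu$ is the Jacquet module. Indeed, a lattice in $\fu$ acts on $\cM$ through characters of finite order, and the nontrivial ones contribute no homology. One then passes to the limit over lattices.

Let $z_p$ and $z'_p$ be the central elements of the Levi quotient $\GL(U)\times\GL(V/U)$ given by the scalar $p$ on $U$ and on $V/U$ respectively. Let $\nu$ be the character $|\det|_f^{-1}$ of $\GL(V/U)(\A_f)$. On rational points it equals $|\det|_\infty$. Push-forward to $V/U$ and restriction of densities to $U$ give surjections
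\[
\alpha:S(V)_\fu\to S(V/U),\qquad\beta:S(V)_\fu\to S(U)\otimes\nu .
\]

\begin{lem}\label{jac}
The module $\ker\beta$ has an exhaustive increasing filtration, indexed by the primes, such that $z_p$ acts locally with finite order on the $p$-th quotient. The same holds for $\ker\alpha$, with $p^{-n}z'_p$ in place of $z_p$.
\end{lem}

\begin{proof}
Over $\Q_p$, the group $\fu$ is transitive on each fibre of $V\to V/U$ other than $U$. So the local kernel $\ker\beta_p$ is mapped isomorphically by $\alpha_p$ onto the densities on $(V/U)(\Q_p)\smallsetminus0$. In particular $\GL(U)(\Q_p)$ acts trivially on it. It also follows that $\ker\alpha_p$ embeds in $S_p(U)\otimes\nu_p$, where the scalar $p$ on $V/U$ acts by $p^n$. Each global kernel is the sum over $p$ of the local kernel at $p$ tensored with the other local factors. On those factors $p$ is a unit, and so acts locally with finite order.
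\end{proof}

\begin{theo}\label{aut}
Let $m\ge2$, and let $E$ be an irreducible polynomial representation of $G=\GL(V)$ of degree $k$. Put $\cM=S(V)$ if $k>0$ and $\cM=S^0(V)$ if $k=0$.
\begin{itemize}
\item[(a)] $H_j(G;\cM\otimes E)=0$ for $j<2m-2$.
\item[(b)] If $E=\Sym^kV$ and $L$ is a line, the map $H_j(P_L;K_L\cap(\cM\otimes E))\to H_j(G;\cM\otimes E)$ is surjective for all $j$.
\end{itemize}
\end{theo}

\begin{proof}
We work with the dual cohomology groups. Let $\cF$ be the space of automorphic forms on $G(\Q)\backslash G(\A)$ on which $\R_{>0}$ acts as on $E$, and which are killed by a power of the annihilator of $E$ in the centre of the enveloping algebra. For a module $\cB$ of this kind put
\[
C^*(\cB)=C^*(\mathfrak{gl}_m,O(m)\R_{>0};\cB\otimes E^*),\qquad\sH^*(\cM,\cB)=\Ext^*_{G(\A_f)}(\cM,C^*(\cB)),
\]
where $\Ext$ is taken among smooth representations. We use two theorems of Franke.

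\begin{itemize}
\item[(F1)] \cite[Th.~18]{Fr} The inclusion of $C^*(\cF)$ in the de Rham complex of the adelic locally symmetric space, with coefficients in $E^*$, is a quasi-isomorphism.
\item[(F2)] \cite[Th.~14]{Fr}, see also \cite[\S3]{LS}. The module $\cF$ has a finite filtration whose quotients are direct sums of \emph{pieces}. Each piece is a direct summand of a module $\Ind_Q^G(\pi\otimes\Sym\mathfrak a_Q)$. Here $Q$ is a standard parabolic subgroup, induction is normalised, and $\Sym\mathfrak a_Q$ is the space of polynomials in the logarithms of the moduli of the characters of $Q$ that are trivial on the centre of $G$. Further, $\pi=\pi_1\otimes\dots\otimes\pi_r$, where $\pi_i$ is a unitary discrete automorphic representation twisted by $|\det|^{\lambda_i}$, with real $\lambda_1\ge\dots\ge\lambda_r$. The identification is given by main values of derivatives of Eisenstein series.
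\end{itemize}

The de Rham complex in (F1) is the derived smooth coinduction of $E^*$ from $G(\Q)$ to $G(\A_f)$. So Shapiro's lemma gives
\[
H^*(G;(\cM\otimes E)^*)=\sH^*(\cM,\cF).
\]
For a piece $\cB$, the cohomology of $C^*(\cB)$ is a direct summand of a finite sum of copies of $\Ind\pi_f=\bigotimes'I_p$ \cite[III.3.3]{BW}. Only finitely many pieces occur at each level. Their direct sum is thus also their product in the smooth category, and commutes with $\sH^*$.

\smallskip\noindent
\emph{Step 1: the pieces that contribute.} The group $\Ext^*(S(V),\bigotimes'I_p)$ is dual to the restricted tensor product of the smooth homology groups $H_*(G(\Q_p);S_p(V)\otimes I_p^\vee)$. This product is taken with respect to the classes of the spherical vectors, which lie in $H_0$. It therefore vanishes unless
\[
\Hom_{G(\Q_p)}(S_p(V),I_p)\ne0\quad\text{for almost all }p .
\]
Assume this, and take such a $p$ at which $\pi$ is unramified. Embed each $\pi_{i,p}$ in a principal series, so that $I_p\subset\Ind_B^G(\chi_1,\dots,\chi_m)$.

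Filter $S_p(V)$ by the standard flag $(V_j)$. On the Jacquet module of the stratum $V_j\smallsetminus V_{j-1}$, the $i$-th factor of the torus acts trivially for $i<j$ and by $|\cdot|^{-1}$ for $i>j$. The stratum $0$ is of the same form with $j=1$. By Frobenius reciprocity, $(\chi_1,\dots,\chi_m)$ is therefore the sequence
\begin{equation}\label{seq}
|\cdot|^{-(m-1)/2},\ |\cdot|^{-(m-3)/2},\ \dots,\ |\cdot|^{(m-3)/2},
\end{equation}
in this order, with one further character inserted somewhere. The central character shows that the real exponent of the inserted character is $s_0=k+(m-1)/2$.

Any two of these real exponents differ by at least $1$. Two Satake exponents of a cuspidal representation differ by less than $1$ \cite[Cor.~2.5]{JS}. By the classification of the discrete spectrum \cite{MW}, every $\pi_i$ is then a character. Its exponents form an increasing segment of step $1$ centred at $\lambda_i$. They also give its infinitesimal character, so $E=\Sym^kV$.

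The segments are disjoint and their centres decrease, so the first one ends with $s_0$. If $s_0$ stands in first position, the remaining exponents increase, and so they form a single segment. Otherwise the first segment runs from $-(m-1)/2$ to $s_0$, which forces $r=1$ and $k=0$. Hence only the following pieces contribute:
\begin{itemize}
\item the constants, when $k=0$;
\item the pieces with $Q=P_L$ and $\pi=\chi|\cdot|^{s_0}\otimes|\det|^{-1/2}$, for $\chi$ a Dirichlet character.
\end{itemize}
Let $\Pi$ be the sum of the latter. If $S(V)$ is replaced by the trivial module $\C$, the exponents must increase throughout, and only the constants contribute.

\smallskip\noindent
\emph{Step 2: the constants.} Let $k=0$. We claim that the mass induces an isomorphism
\[
\Ext^*_{G(\Q_p)}(\C,\C)\to\Ext^*_{G(\Q_p)}(S_p(V),\C).
\]
The quotient $|\det|^{-1}$ of $S_p(V)$, given by the stratum $0$, does not contribute, by its central character. By Shapiro's lemma, the open stratum gives the cohomology of the stabiliser of a vector, which is that of $\GL_{m-1}(\Q_p)$. For every $r\ge1$, the smooth cohomology of $\GL_r(\Q_p)$ is the exterior algebra on the valuation of the determinant \cite[Ch.~X]{BW}. As $m\ge2$, the claim follows. Taking restricted tensor products gives $\sH^*(S^0(V),\C)=0$.

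The Eisenstein series attached to $\Pi$ are holomorphic at $s_0$, except for a simple pole with constant residue when $k=0$ and $\chi=1$. So their derivatives define an equivariant map from $\Pi$ to $\cF$ modulo the constants. By (F2) this map is injective, and its cokernel is built from the remaining pieces. Hence in all cases
\begin{equation}\label{eis}
H^*(G;(\cM\otimes E)^*)=\sH^*(\cM,\Pi).
\end{equation}

\smallskip\noindent
\emph{Step 3: proof of (a).} Write the Levi quotient of $P_L$ as $\GL_1\times\GL_{m-1}$, with coordinate $t$ on $\GL_1$. Without normalisation, $\Pi$ is induced from the characters $\chi(t)|t|^{k+m-1}|\det|^{-1}$. The weight $k+m-1$ in $t$ occurs in $H^{\rm Lie}_a(\fu;E)$ only for $a=m-1$, and
\[
H^{\rm Lie}_{m-1}(\fu;E)=t^{k+m-1}\otimes{\det}^{-1}.
\]
By \cite[III.3.3]{BW}, the multiplicity space of $H^q(C^*(\Pi))$ for a given $\chi$ is either zero or
\[
H^{q-(m-1)}\bigl(\mathfrak{sl}_{m-1},O(m-1);\operatorname{sgn}\det\bigr).
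\]
This is the sign eigenspace of $O(m-1)$ in the cohomology of $SU(m-1)/SO(m-1)$. That eigenspace is zero when $m-1$ is odd. Otherwise it consists of the multiples of the Euler class, which has degree $m-1$. So $C^*(\Pi)$ has no cohomology below degree $2m-2$, and \eqref{eis} gives (a).

\smallskip\noindent
\emph{Step 4: proof of (b).} The top row of the spectral sequence for $\fu\subset P_L$ gives an edge map
\[
\varepsilon:H_{j-m+1}\bigl(\GL_1\times\GL_{m-1};\ \cM_\fu\otimes H_{m-1}^{\rm Lie}(\fu;E)\bigr)\to H_j(P_L;\cM\otimes E).
\]
The image of $\cM\otimes E$ in $M(V/L)$ has trivial action of $\fu$ and of $z_p$. So the top row for this image vanishes, by the centre principle. Hence the image of $\varepsilon$ comes from $K_L\cap(\cM\otimes E)$. It suffices to show that restriction to $P_L$, followed by the transpose of $\varepsilon$, is injective on \eqref{eis}.

This composite is induced by the constant term along $P_L$, with coefficients projected to $H^{m-1}_{\rm Lie}(\fu;E^*)$. The constant term of the Eisenstein series of $f\in\Pi$ is $f$ plus terms of exponent $0$ in $t$. Those terms, like the constants, lie in an acyclic summand, because $k+m-1\neq0$. By Frobenius reciprocity, the composite is thus obtained by applying $\Ext^*(\cM_\fu,\cdot)$ to the map of cochain complexes induced by one inclusion. It is the inclusion of the functions $\chi(t)|t|^{k+m-1}|\det|^{-1}\cdot\Sym\mathfrak a_{P_L}$ among all smooth functions on the adelic quotient of $\GL_1\times\GL_{m-1}$.

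On the cohomology of both complexes, $z_p$ acts by $p^{-(k+m-1)}$. It acts trivially on $S(V)_\fu/S^0(V)_\fu$. By Lemma~\ref{jac} we may therefore replace $\cM_\fu$ by $S(L)\otimes\nu$. The map is now a tensor product of two maps. For $\GL_1$ it is an isomorphism, since Dirichlet characters span the functions on the finite sets involved. For $\GL_{m-1}$, after a twist by $|\det|$, it is the map from the contribution of the constants to $H^*(\GL_{m-1}(\Q);\operatorname{sgn}\det)$. This is an isomorphism by the last sentence of Step~1, as in \cite{BY}. For $m=2$ both sides are zero.
\end{proof}

\section{Vanishing}\label{s:van}

\begin{theo}\label{van}
If $m\ge2$, then $H_i(\GL(V);R(V))=0$ for all $i\le m-1$.
\end{theo}

\begin{proof}
We may extend scalars to $\C$. By Corollary~\ref{resol}, $H_i(\GL(V);R(V))$ is built from subquotients of the groups
\[
H_{i+d-1}(P_U;\St(V/U)\otimes K_U),\qquad d=\dim U\ge1 .
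\]

First let $d<m$ and $n=m-d$. We show that
\begin{equation}\label{range}
H_j(P_U;\St(V/U)\otimes K_U)=0\qquad\text{for }j\le m+d-2 .
\end{equation}
Compare the spectral sequences of $\fu\subset P_U$ for $M(V)$ and for $M(V/U)$, both tensored with $\St(V/U)$. For $M(V/U)$ the rows $a\ge1$ vanish, since $z_p$ acts on them by $p^a$. On the row $a=0$ the map is $\alpha\otimes1_{\Sym(V/U)}$. Its kernel has no homology by Lemma~\ref{jac}, because the eigenvalues of $z'_p$ on the $p$-th quotient have modulus at least $p^n$. So the group \eqref{range} is built from the rows $a\ge1$ for $M(V)$.

By \eqref{nom}, the coefficient module of such a row is a sum of modules
\[
\St(V/U)\otimes S(V)_\fu\otimes E_1\otimes E_2 .
\]
Here $E_1$ is an irreducible polynomial representation of $\GL(U)$ of degree at least $a$, and $E_2$ is an irreducible algebraic representation of $\GL(V/U)$ of degree at least $-a$. As $E_1$ has positive degree, Lemma~\ref{jac} lets us replace $S(V)_\fu$ by $S(U)\otimes\nu$. Then $z'_p$ acts by $p^{n+\deg E_2}$, so only the rows $a\ge n$ survive. Their terms are
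\[
H_b(\GL(U);S(U)\otimes E_1)\otimes H_c(\GL(V/U);\St(V/U)\otimes\nu\otimes E_2).
\]
The first factor vanishes for $b<2d-2$, by Theorem~\ref{aut}(a). The second vanishes for $c=0$. Indeed, $\St(V/U)$ is generated by an apartment fixed by the diagonal torus, and $\nu=|\det|_\infty$ is not the inverse of an algebraic character of that torus. A nonzero term thus has $a+b+c\ge n+(2d-2)+1=m+d-1$. This proves \eqref{range}.

So for $i\le m-1$, the inclusion of $T^m=M^0(V)$ in $T^\bullet$ induces a surjection
\[
H_{i+m-1}(\GL(V);M^0(V))\to H_i(\GL(V);R(V)).
\]
By Theorem~\ref{aut}(b), every class in the source comes from $H_{i+m-1}(P_L;K_L)$. The inclusion of $K_L$ in $T^\bullet$ factors through the $P_L$-stable subcomplex $\bigoplus_{U\supset L}\St(V/U)\otimes K_L$. That subcomplex is exact, by (St2) for $V/L$. Hence the surjection is zero.
\end{proof}

Choose a generator of every line $L$, and let $\ev_L$ be the corresponding map. For $y\in\St^2(V)\otimes M(V)$, the coefficient of $(L_1|\cdots|L_m)$ in $s(y)$ lies in $M(L_1)\otimes\dots\otimes M(L_m)$. Apply $\ev_{L_1}\otimes\dots\otimes\ev_{L_m}$ to it and sum over all terms. This defines $\kappa(y)\in D^{\otimes m}$. The map $\kappa$ sends products to shuffle products. We write
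\[
y_{L,H}=\rho_{L,H}(y)\in M(L)\otimes\St^2(H)\otimes M(H).
\]

\begin{prop}\label{kappa}
If $y\in\St(V)\otimes R(V)$, then $y_{L,H}\in M(L)\otimes\St(H)\otimes R(H)$, and $\kappa(y)$ does not depend on the chosen generators. The induced map
\[
\kappa:H_0(\GL(V);\St(V)\otimes R(V))\to D^{\otimes m}
\]
is an isomorphism.
\end{prop}

\begin{proof}
Write $r\in R(V)$ as $\sum_Hr_H$ with $r_H\in C(L)\,C(H)$. For a line $W\ne L$, the residues $\res_Wr_H$ vanish unless $W\subset H$. The remaining ones lie in distinct summands $C(L)\,C(H/W)$ of $C(V/W)$. So each of them is zero, which is the first assertion.

By Proposition~\ref{parab}, after identifying each $H$ with $V/L$, the sum $\sum_Hy_{L,H}$ lies in $M^0(L)\otimes\St(V/L)\otimes R(V/L)$. Since $\kappa(y)=\sum_{L,H}(\ev_L\otimes\kappa)(y_{L,H})$, independence of the generators follows by induction.

Now tensor (St2) with $R(V)$. For $\dim U=d\ge2$, Proposition~\ref{parab} and Theorem~\ref{van} give $H_j(N_U;R(V))=0$ for $j\le d-1$. As $N_U$ acts trivially on $\St(V/U)$, also $H_j(P_U;\St(V/U)\otimes R(V))=0$ for $j\le d-1$. So only $d=1$ contributes in degree zero. By Proposition~\ref{parab} and \eqref{D},
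\begin{align*}
H_0(\GL(V);\St(V)\otimes R(V))&\cong H_0(P_L;\St(V/L)\otimes R(V))\\
&\cong D\otimes H_0(\GL(V/L);\St(V/L)\otimes R(V/L)).
\end{align*}
This isomorphism is $y\mapsto\sum_{L,H}(\ev_L\otimes1)(y_{L,H})$, and we conclude by induction.
\end{proof}

\section{Injectivity}\label{s:inj}

Primitive elements of $\cA$ inject into its indecomposables. So we can choose a linear retraction $\cA\to D$ that kills $1$ and all products. Applying it to each factor of the iterated coproduct gives maps $\kappa^\mot_m:\cA\to D^{\otimes m}$. Together they form a morphism to the shuffle algebra on $D$. The map $\kappa_m^\mot$ kills words of depth less than $m$, and on words of depth $m$ it is the $m$-fold iterate of $\partial$.

\begin{prop}\label{comp}
Let $y\in\St(V)\otimes R(V)$, and let $h$ be nonzero on every line occurring in $s(y)$. Then $\kappa^\mot_m(\Psi_h(y))=\kappa(y)$.
\end{prop}

\begin{proof}
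By Lemma~\ref{basis}, $y=\sum_v\langle v\rangle\otimes\varphi_v$ with $v$ normalised, and $\Psi_h(y)=\sum_v\w(v,\varphi_v)$. Choose the normalised generator on every line outside $\ker h$, and any generator on the other lines. Now apply \eqref{coact}. The vector $e_1=v_1$ is the chosen generator of its line.

For $j\ge2$, the vector $e_j$ may differ from the chosen generator. Passing to the latter changes $\ev_{e_j}$ by a map that factors through the mass. The families $v^j$ and $v^{j-1}$ have the same image in $V/\Q e_j$. So the two terms of index $j$ change by the same amount, and their difference is unaltered. Comparing with \eqref{rho}, we get
\[
\partial\Psi_h(y)=\sum_{L,H}(\ev_L\otimes\Psi_h)(y_{L,H}).
\]
By Proposition~\ref{kappa}, each $y_{L,H}$ is regular in the variable $H$. The lines of its symbol occur in $s(y)$. The result follows by induction on $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
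Since $J\subset\ker I^\mot$, we have surjections $\cZ\to\cH$ and $\cZ/\tau\cZ\to\cA$. The map $\kappa_m^\mot$ induces
\begin{equation}\label{final}
\gr_m\fq\longrightarrow D^{\otimes m}/(\text{shuffle products}).
\end{equation}
We claim that this map is bijective. For $m=1$ this follows from (M2), because the relations listed there hold in $\fq$, by \eqref{inv} and the monomial relations of depth one.

Let $m\ge2$. Surjectivity follows from Propositions \ref{kappa} and \ref{comp}. By Corollary~\ref{enough}, an element of the kernel has the form $\Psi(y)$ with $y\in\St(V)\otimes R(V)$. By Proposition~\ref{comp}, $\kappa(y)$ is a sum of shuffle products. But $\kappa$ is multiplicative, and bijective on coinvariants in every dimension. So the class of $y$ in the coinvariants is a sum of products, and $\Psi(y)=0$. This proves the claim.

The map \eqref{final} factors through the indecomposables of $\cA$. By induction on the depth, $\fq$ therefore injects into them, and so is isomorphic to them. The Hopf algebra $\cA$ is a polynomial algebra, so $\cZ/\tau\cZ\to\cA$ has a graded algebra section. This section is surjective on indecomposables, hence surjective. Thus $\cZ/\tau\cZ\cong\cA$.

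Finally, let $z\in\cZ$ be homogeneous with image $0$ in $\cH$. Its image in $\cA$ is zero, so $z=\tau z'$. Since $\cH$ is a domain, $z'$ also has image $0$. Induction on the weight gives $z=0$.
\end{proof}

\section{Consequences and conclusion}

Theorem~\ref{main} identifies $\MR$ with $\Spec\cH$, so Corollary~\ref{tors} follows from (M1). It also shows that $\cZ$ is a polynomial algebra. By \eqref{final}, free generators are $\tau$ together with lifts of homogeneous bases of the spaces $D^{\otimes m}/(\text{shuffle products})$. This is the counterpart for $\MR$ of the theorem of Écalle and Racinet on formal polyzetas.

The theorem applies to every fixed level $N$. A combination of words of level $N$ vanishes motivically if and only if it lies in $J$. This covers the regularisation relations, the associator relations at level~1, and every motivic relation of the kind called non-standard in \cite{Zhao}. Under the period conjecture, $J$ is the ideal of all algebraic relations over $\Q$ between the complex numbers themselves.

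A derivation of a relation of level $N$ may pass through higher levels. Our proof does not bound those levels, nor the exponents $b_i$, because Step~1 of Theorem~\ref{aut} uses infinitely many primes. In particular it does not decide whether the relations DMRD alone suffice at level~1. It would be interesting to know whether finitely many auxiliary primes are enough for each $N$.

\end{document}
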